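\documentclass[reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\ft}{{}^{\tau}}
\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
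\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fT}{\mathfrak T}

\title[Eisenstein series in Chow groups]{Eisenstein series with values in\\ Chow groups of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split reductive group over a finite field with simply connected derived group. The horospherical cycles on a moduli stack of $G$-shtukas form an infinite family of cycles of middle dimension. We prove that their generating series satisfies Langlands' functional equations modulo rational equivalence. On every quasi-compact open substack the series is a rational function, and the cycles span a finite-dimensional subspace of the Chow group. The type of $G$, the number of legs and the bounds at the legs are arbitrary.
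\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Theta series and Eisenstein series are the two sides of the Siegel--Weil formula. Over function fields, Feng, Yun and Zhang \cite{FYZ1} constructed special cycles on moduli stacks of Hermitian shtukas with $r$ legs. They identified the degrees of these cycles with $r^{\rm th}$ central derivatives of non-singular Fourier coefficients of a Siegel--Eisenstein series. In \cite{FYZ2} they assembled the cycles into theta series with values in Chow groups and conjectured modularity. On the generic fiber this was proved in cohomology in \cite{FYZ3}, and in Chow groups by Feng and Khan \cite{FK}.

In that theory the theta series is lifted to a cycle, while the Eisenstein series remains a function. Those theta series are tied to classical dual pairs, but Eisenstein series exist for every reductive group. One may therefore ask whether Eisenstein series also lift to Chow groups of shtukas, together with their continuation and functional equations. For divisors on the moduli of rank two shtukas with two legs, the functional equation was found by Ding \cite{Ding}, following ideas of Anderson \cite{And} and Drinfeld. In higher codimension the Chow groups are not known to be finite-dimensional and carry no useful topology, so even the convergence of such a series has no evident meaning.

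In this paper we answer the question for the unramified Borel Eisenstein series, for groups of every Dynkin type and in every codimension that occurs.

\subsection{Statement of main result}

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $k=\mathbf F_q$, with canonical bundle $\omega$. Let $G\supset B\supset T$ be a split reductive group over $k$ with a Borel subgroup and a split maximal torus. We assume that the derived group of $G$ is simply connected. The characteristic is arbitrary.

Let $K\supset k$ be an algebraically closed field. Fix \emph{legs} $x_1,\dots,x_r\in X(K)$ whose Frobenius orbits are infinite and pairwise disjoint. For example, they may be the coordinates of a geometric generic point of $X^r$. Fix dominant coweights $\mu_1,\dots,\mu_r$ whose sum lies in the coroot lattice, and put $d=\sum_i\langle\rho,\mu_i\rangle$. Let $\Sht$ be the moduli stack over $K$ of $G$-shtukas with legs $x_i$ bounded by $\mu_i$. It is a Deligne--Mumford stack of dimension $2d$, usually singular and not quasi-compact.

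\subsubsection{Horospherical cycles}
Let $\lambda=(\lambda_1,\dots,\lambda_r)\in X_*(T)^r$ satisfy $\sum\lambda_i=0$. The isomorphism classes of $T$-shtukas over $K$ of type $\lambda$ form a torsor $\fT^\lambda$ under
\[
\Lambda=X_*(T)\otimes\Pic(X).
\]
Let $V(\mu_i)_{\lambda_i}$ be the $\CC$-vector space with basis the Mirkovi\'c--Vilonen cycles of type $\mu_i$ and weight $\lambda_i$. Put $V_\lambda=\bigotimes_iV(\mu_i)_{\lambda_i}$.

For $\cT\in\fT^\lambda$, the $G$-shtukas equipped with a reduction to $B$ inducing $\cT$ form a stack of dimension $d$ which is finite over $\Sht$. In \S\ref{s:horo} we obtain from it a $d$-cycle $h(\cT,v)$ on $\Sht$, depending linearly on $v\in V_\lambda$. Fix a quasi-compact open substack $U\subset\Sht$, and put
\begin{equation}\label{eq:Eis}
e(\cT)=\deg\cT+(2g-2)\rho^\vee\in X_*(T),\qquad
\Eis(\cT)=q^{\langle\rho,e(\cT)\rangle}\,h(\cT,-)|_U .
\end{equation}
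Thus $\Eis$ is a function on $\fT=\coprod_\lambda\fT^\lambda$, with values in $\Hom(V_\lambda,\Ch_d(U))$ on $\fT^\lambda$. Its values are the coefficients of our Eisenstein series.

\subsubsection{The main result}
The group $\Lambda$ acts on such functions by $([t]f)(\cT)=f(\cT\otimes t)$. Choose a line bundle $\mathcal N$ of degree one on $X$. For a positive root $\beta$, define the operators
\[
y_\beta=[\beta^\vee(\mathcal N)],\qquad
\delta_\beta=q+q^{-1}-y_\beta-y_\beta^{-1},\qquad
\zeta_\beta=\sum_{D\ge0}q^{-\deg D}\,[\beta^\vee(\cO(D))].
\]
Here $D$ runs over effective divisors on $X$. The operator $\zeta_\beta$ is the usual normalizing $L$-factor, and $\delta_\beta$ accounts for the usual poles. The function
\[
\Eis^*=\Big(\prod_{\beta>0}\delta_\beta\,\zeta_\beta\Big)\Eis
\]
is given at each point by a finite sum (Proposition \ref{p:finite}).

For a simple root $\alpha$, put
\[
s_\alpha*\cT=s_\alpha(\cT)\otimes\alpha^\vee(\omega^{-1}),
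\]
so that $e(s_\alpha*\cT)=s_\alpha e(\cT)$. In \S\ref{ss:local} we construct linear maps $S_\alpha\colon V_\lambda\to V_{s_\alpha\lambda}$. They are defined one leg at a time on the affine Grassmannian and do not involve the curve.

\begin{thm}\label{th:main}
Let $U\subset\Sht$ be a quasi-compact open substack.
\begin{enumerate}
\item We have $\Eis^*(\cT)=0$ for all but finitely many $\cT\in\fT$.
\item For every simple root $\alpha$, every $\cT\in\fT^\lambda$ and every $v\in V_\lambda$,
\[
\Eis^*(\cT)(v)=\Eis^*(s_\alpha*\cT)(S_\alpha v)\qquad\text{in }\Ch_d(U).
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{c:main}
\begin{enumerate}
\item The classes $h(\cT,v)$, for all $\cT$ and $v$, span a finite-dimensional subspace of $\Ch_d(U)$.
\item Fix $\cT\in\fT^\lambda$ and $v\in V_\lambda$. For a character $\chi\colon\Lambda\to\CC^\times$, the series
\[
E(\chi)=\sum_{t\in\Lambda}\Eis(\cT\otimes t)(v)\,\chi(t)^{-1}
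\]
converges absolutely in this subspace when $|\chi(y_\beta)|<q^{-1}$ for all $\beta>0$. It extends to a rational function of $\chi$, and
\[
E(\chi)\prod_{\beta>0}\chi(\delta_\beta)\,L(1,\chi\circ\beta^\vee)
\]
is a Laurent polynomial.
\end{enumerate}
\end{cor}

\subsubsection{Relation to earlier work}
When $r=0$, the stack $\Sht$ is the groupoid $\Bun_G(k)$. The theorem is then Harder's theorem on the Borel Eisenstein series \cite{Har}. His reduction to semisimple rank one underlies the geometric treatments of Kapranov \cite{Kap} and of Braverman and Gaitsgory \cite{BG}, and we follow it too. For $G=\GL_2$ with two minuscule legs, the relations are among those found by Ding \cite{Ding}. His work shows that the classes $h(\cT,v)$ are far from trivial already in that case.

The stacks of parabolic shtukas were studied by Varshavsky \cite{Var}, V.~Lafforgue \cite{Laf} and Xue \cite{Xue}. Xue uses them to define constant terms in $\ell$-adic cohomology. What is new here is that the relations hold modulo rational equivalence, in arbitrary codimension, and for arbitrary coweights. The last point is needed to reach $G_2$, $F_4$ and $E_8$, which have no non-zero minuscule coweights.

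\begin{remark}
The motivation for \cite{FYZ1} is the Beilinson--Bloch conjecture, which concerns the cuspidal part of the Chow group. Our theorem falls short of that goal. It treats only the part spanned by horospherical cycles for the Borel subgroup, without level structure and for Frobenius-independent legs. We do not prove that all relations among these cycles follow from Theorem \ref{th:main}.
\end{remark}

\subsection{Method of proof}
The proof has three steps, which are the three parts of the paper.

\subsubsection{Step (1)}
We construct the cycles $h(\cT,v)$ by pulling back Mirkovi\'c--Vilonen cycles along a local model. Because the legs are Frobenius-independent, a morphism from a rank one shtuka can vanish only along a divisor defined over $k$. For this reason no compactification of $\Bun_B$ is needed.

\subsubsection{Step (2)}
We prove the functional equation for one simple reflection. The rational equivalences come from a Poisson summation formula for shtukas of vector bundles, which we prove by computing two Euler classes. We apply it to the shtukas for a Levi subgroup of semisimple rank one, made smooth by a Demazure resolution. We then carry the resulting identity to the singular stack $\Sht$ through a correspondence adapted to each Mirkovi\'c--Vilonen cycle.

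\subsubsection{Step (3)}
The coefficients of $\Eis$ are supported in a cone. By Step (2), after multiplication by a suitable polynomial their support is also stable under the Weyl group, and is therefore finite. This algebraic argument takes the place of analytic continuation.

\subsection{Notation}
Chow groups have complex coefficients. We use intersection theory on stacks as in \cite{Vis,Kre}, and the conventions of \cite{Ful}. In particular $\PP(V)$ classifies lines in $V$.

For a $K$-scheme $S$ with absolute $q$-Frobenius $\Fr$, we write $\ft(-)$ for pullback along $\mathrm{id}_X\times\Fr$. For a group $H$ over $k$, an \emph{$H$-shtuka} over $S$ is an $H$-torsor $\cG$ on $X\times S$ with an isomorphism $\cG\cong\ft\cG$ away from the legs. We identify the completed local ring of $X_K$ at each $x_i$ with $O=K[[z]]$. The \emph{position} of a shtuka at $x_i$ is the point of the affine Grassmannian $\Gr_H$ defined by $\cG$ once $\ft\cG$ is trivialized over $O$. We write $L^+H$ for the positive loop group and $L^nH$ for its quotient modulo $z^n$.

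The half sums of positive roots and coroots are $\rho$ and $\rho^\vee$. For a $T$-torsor $\cT$ and a weight $\nu$, the associated line bundle is $\cT_\nu$. The degree of $\cT$ is defined by $\langle\nu,\deg\cT\rangle=\deg\cT_\nu$. We fix a finite set $\Xi$ of generators of the monoid of dominant weights.

\part{The cycles}

\section{Local models}

In this section $H$ is a parabolic subgroup of a split reductive group, possibly the whole group. A \emph{bound} for $H$ is a tuple $Z=(Z_1,\dots,Z_r)$ of $K$-schemes of finite type. Each $Z_i$ carries an action of $L^nH$, for some large $n$, and an $L^+H$-equivariant map to $\Gr_H$. Let $\Sht_H^Z$ be the stack of $H$-shtukas together with lifts of their positions to $[L^+H\backslash Z_i]$. It is a Deligne--Mumford stack locally of finite type, by \cite[Proposition 2.16]{Var} and representability over the stack for the ambient reductive group. It has a map
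\[
\varepsilon\colon\Sht^Z_H\longrightarrow\fL^Z_H:=\prod_i[L^nH\backslash Z_i].
\]
Taking $H=G$ and $Z_i=\Gr_G^{\le\mu_i}$ gives $\Sht$.

\begin{lemma}\label{l:model}
\begin{enumerate}
\item The map $\varepsilon$ is smooth of relative dimension $rn\dim H$. In particular $\dim\Sht_H^Z\le\sum\dim Z_i$. If the $Z_i$ are smooth and equidimensional, then $\Sht^Z_H$ is smooth of pure dimension $\sum\dim Z_i$.
\item Let $P\to M$ be a Levi quotient, and let $Z\to Z'$ be an equivariant map of bounds over $\Gr_P\to\Gr_M$. Then
\[
\Sht_P^Z\longrightarrow\Sht_M^{Z'}\times_{\fL_M^{Z'}}\fL_P^Z
\]
is smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard; see \cite[\S2]{Laf} and \cite[\S3]{Xue}. We recall the argument.

Consider the Hecke stack of modifications $\cG\dashrightarrow\cG'$ with bound $Z$. Via $\cG'$ it is the bundle over $\Bun_H$ with fiber $\prod Z_i$, associated with the torsor of trivializations of $\cG'$ on $\sum nx_i$. Hence it is smooth over $\Bun_H\times\fL_H^Z$, with relative tangent bundle $H^0(\sum nx_i,\ad\cG')$.

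The stack $\Sht_H^Z$ is obtained by imposing $\cG'=\ft\cG$, and Frobenius has zero differential. By \cite[Lemme 2.13]{Laf}, the map $\varepsilon$ is smooth with relative tangent bundle $H^0(\sum nx_i,\ad\ft\cG)$. This gives (1). In (2), both sides are smooth over $\fL_P^Z$, and the map is surjective on relative tangent bundles.
\end{proof}

\section{Horospherical cycles}\label{s:horo}

\subsection{Sections of a shtuka}
Let $S$ be a Deligne--Mumford stack of finite type over $K$, and let $\cE$ be a shtuka of vector bundles over $S$. Let $\cZ(\cE)$ be the $S$-stack of sections $t$ of $\cE$ that satisfy $t=\ft t$ away from the legs and are non-zero on every geometric fiber. Let $\cZ^\circ(\cE)\subset\cZ(\cE)$ be the locus where $t$ vanishes nowhere on the curve. These are linear versions of the special cycles of \cite[\S7]{FYZ1}.

\begin{lemma}\label{l:sections}
The map $\cZ(\cE)\to S$ is finite and unramified. Moreover
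\begin{equation}\label{eq:sat}
\cZ(\cE)=\coprod_{D\ge0}\cZ^\circ(\cE(-D)),
\end{equation}
where $D$ runs over effective divisors on $X$ over $k$. Only finitely many terms are non-empty.
\end{lemma}

\begin{proof}
Choose $N$ such that $\ft\cE\subset\cE^\sharp:=\cE(N\sum x_i)$. Choose an effective divisor $D_0$ over $k$ such that $\cE(D_0)$ has no $H^1$ on the fibers. Let $V$ and $W$ be the direct images on $S$ of $\cE(D_0)$ and $\cE^\sharp(D_0)$. Both $V$ and $\Fr^*V$ are subbundles of $W$.

The equation $\ft v=u^{q-1}v$ on $\PP(V\oplus\cO)$ has no solution with $u=0$. Hence the locus $\{v=\ft v\}$ in the total space of $V$ is proper and affine over $S$, and so finite. It is unramified because $V\to W$ is injective on fibers. Its zero section is therefore open and closed, and $\cZ(\cE)$ is closed in the complement. This proves the first assertion.

Let $t$ be a point of $\cZ(\cE)$ over an algebraically closed field $K'$, and let $D$ be its divisor of zeros. The divisor $\ft D-D$ is supported on the legs. Its coefficients add up to zero along every Frobenius orbit in $X(K')$, and each orbit contains at most one leg. Thus $\ft D=D$, so $D$ is defined over $k$. Its degree is bounded because $S$ is of finite type.

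Finally, a divisor $D$ over $k$ avoids the legs. The Frobenius-invariant sections of $\cE|_D$ therefore form a finite \'etale group over $S$, and the condition $t|_D=0$ is open and closed. This gives \eqref{eq:sat}.
\end{proof}

\subsection{Parabolic shtukas}
Let $P\supset B$ be a parabolic subgroup with Levi quotient $M$, and put $A=M/M^{\rm der}$. For $\kappa\in X_*(A)$, let $Y^P_\kappa(\mu)$ be the fiber of $\Gr_P\times_{\Gr_G}\Gr_G^{\le\mu}$ over $z^\kappa\in\Gr_A$. It is a locally closed subscheme of $\Gr_G^{\le\mu}$.

Let $\cA$ be an $A$-shtuka over $K$ of type $(\kappa_i)$. The stack of $A$-shtukas of this type is a disjoint union of copies of the classifying stack of $A(k)$. Thus $\cA$ defines a finite \'etale map from $\Spec K$ to it. We denote base change along this map by the suffix $(\cA)$. With the bound $(Y^P_{\kappa_i}(\mu_i))_i$ we obtain a stack $\Sht_P(\cA)$. It classifies a point of $\Sht$, a reduction of that shtuka to $P$, and an isomorphism of the induced $A$-shtuka with $\cA$.

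\begin{prop}[cf. \cite{Var}]\label{p:finite}
\begin{enumerate}
\item The map $\Sht_P(\cA)\to\Sht$ is finite.
\item There is a constant $c_U$ with the following property. If the image of $\Sht_B(\cT)$ meets $U$, then $\langle\nu,e(\cT)\rangle\le c_U$ for all $\nu\in\Xi$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose finitely many dominant weights $\nu$ that generate $X^*(A)$ and for which the highest weight lines in the Weyl modules $V^\nu$ give a closed embedding $G/P\subset\prod\PP(V^\nu)$. Then $G/[P,P]$ is closed in $\prod(V^\nu\smallsetminus0)$.

A reduction of $\cG$ to $P$ inducing $\cA$ is therefore a collection of subbundles $\cA_\nu\subset V^\nu_\cG$ satisfying closed conditions. It is a reduction of the shtuka exactly when these maps commute with Frobenius. So $\Sht_P(\cA)$ is closed in the fiber product over $\Sht$ of the stacks $\cZ^\circ(V^\nu_\cG\otimes\cA_\nu^{-1})$. Now (1) follows from Lemma \ref{l:sections}.

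For (2), the degrees of the line subbundles of $V^\nu_\cG$ are bounded above as $\cG$ varies in $U$.
\end{proof}

Write $Y_\lambda(\mu)=Y^B_\lambda(\mu)$. By \cite[Theorem 3.2]{MV}, and \cite{NP} in characteristic $p$, this scheme is empty or of pure dimension $\langle\rho,\mu+\lambda\rangle$. It is non-empty for only finitely many $\lambda$. Its irreducible components are the Mirkovi\'c--Vilonen cycles, and $V(\mu)_\lambda$ is its top-dimensional Chow group. The components are stable under the connected group $L^+B$.

\begin{defn}
Let $\cT\in\fT^\lambda$ and $v\in V_\lambda$. Regard $v$ as a top-dimensional cycle on $\prod_i[L^nB\backslash Y_{\lambda_i}(\mu_i)]$. Take its flat pullback to $\Sht_B(\cT)$, and let $h(\cT,v)$ be the pushforward to $\Sht$. This cycle has dimension $\sum\langle\rho,\mu_i+\lambda_i\rangle=d$.
\end{defn}

\part{Semisimple rank one}

\section{Poisson summation for cycles}\label{s:poisson}

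Let $S$ be a smooth equidimensional Deligne--Mumford stack of finite type over $K$. Consider a shtuka of vector bundles over $S$ given by a diagram
\[
\cE\hookrightarrow\cE^\sharp\hookleftarrow\ft\cE .
\]
Assume that both cokernels are supported on the legs and flat of rank $c$ over $S$. Let $Q_0$ and $Q_1$ be the direct images on $S$ of $\cE^\sharp/\cE$ and $\cE^\sharp/\ft\cE$. Applying $\underline{\Hom}(-,\omega)$ gives a diagram
\[
\cF\hookleftarrow\cF^\flat\hookrightarrow\ft\cF .
\]
Put $\cZ^\sharp=\cZ(\cE)$. Let $\cZ^\flat\subset\cZ(\cF)$ be the closed substack of sections that lie in $\cF^\flat$. We write $[\cZ^\sharp]$ and $[\cZ^\flat]$ for the pushforwards to $S$ of their fundamental cycles.

\begin{prop}\label{p:poisson}
Assume that $\cZ^\flat$ is smooth of pure dimension $\dim S-c$, and that $\dim\cZ^\sharp\le\dim S-c$. Then in $\Ch^c(S)$,
\begin{equation}\label{eq:poisson}
[\cZ^\sharp]+c_c(Q_0)=q^{\chi(\cE)}\big((-1)^c[\cZ^\flat]+c_c(Q_1)\big).
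\end{equation}
\end{prop}

Here $\chi(\cE)$ is the Euler characteristic on the fibers. For $c=0$ the formula is Riemann--Roch, and for $c=1$ it is a form of the relations of Anderson, Drinfeld and Ding \cite{And,Ding}. In general it is a variant of the split case of modularity \cite{FYZ2,FK}, and we do not regard it as new. We give a direct proof of the form that we need.

\begin{proof}
Choose a large effective divisor $D_0$ over $k$ such that $\cE(D_0)$ has no $H^1$ on the fibers. Let $V$ and $W$ be the direct images of $\cE(D_0)$ and $\cE^\sharp(D_0)$, of ranks $N\ge1$ and $N+c$. Then $W/V=Q_0$ and $W/\Fr^*V=Q_1$. By the splitting principle, $c_j(\Fr^*V)=q^jc_j(V)$.

The direct image of $\cE(D_0)/\cE$ is a vector bundle identified with its Frobenius pullback. It suffices to prove \eqref{eq:poisson} on a finite \'etale cover of $S$. We may therefore assume that this bundle is $I\otimes_k\cO_S$, where $I$ is a $k$-vector space of dimension $m=N-\chi(\cE)$. Taking polar parts along $D_0$ gives a map $W\to I\otimes\cO_S$ that commutes with Frobenius on $V$. For $\xi\in I^\vee$, we also write $\xi$ for the resulting map $W\to\cO_S$. Thus $\xi(\ft v)=\xi(v)^q$.

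By Serre duality, restriction to $D_0$ identifies the sections of $\cF^\flat$ with the sections of $I^\vee\otimes\cO_S$ that vanish on $W$. This holds after any base change and respects Frobenius. Hence
\[
\cZ^\flat=\coprod_{0\ne\xi\in I^\vee}S_\xi,
\]
where $S_\xi\subset S$ is the zero locus of $\xi\colon W\to\cO_S$. By assumption, $S_\xi$ is smooth of codimension $c$.

Let $\cY$ be the complement of the zero section in the locus $\{v=\ft v\}$ in the total space of $V$. The section $v-\ft v$ of $W$ gives $\cY$ a localized top Chern class. For an open and closed substack $\cY'\subset\cY$, let $\langle\cY'\rangle\in\Ch^c(S)$ be the pushforward of the part of this class on $\cY'$.

Taking polar parts is a locally constant map $\cY\to I$. Let $\cY_a$ be its fiber over $a\in I$. Then $\cY_0=\cZ^\sharp$. It has the expected dimension in a smooth stack, so $\langle\cY_0\rangle=[\cZ^\sharp]$.

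\emph{The first Euler class.} On $\PP(V\oplus\cO)$, consider the section $\ft v-u^{q-1}v$ of $W\otimes\cO(q)$. Its zero locus is the disjoint union of $\cY$ and the zero section of $V$. The excess bundle along the zero section is $Q_0$. The pushforward to $S$ of the top Chern class of $W\otimes\cO(q)$ is
\[
\sum_j c_j(W)\,q^{N+c-j}s_{c-j}(V)=q^N\big[c(W)/c(\Fr^*V)\big]_c=q^Nc_c(Q_1).
\]
Therefore
\begin{equation}\label{eq:euler1}
c_c(Q_0)+\sum_{a\in I}\langle\cY_a\rangle=q^Nc_c(Q_1).
\end{equation}

\emph{The second Euler class.} Fix $\xi\neq0$. Let $p\colon\widetilde S\to S$ be the blow-up of $S_\xi$, with exceptional divisor $E$. Let $W'$ be the kernel of the surjection $\xi\colon p^*W\to\cO(-E)$. On $\PP(p^*V)$, consider
\[
s=\ft v-\xi(v)^{q-1}v.
\]
We have $\xi(s)=0$, so $s$ is a section of $W'\otimes\cO(q)$.

At a zero of $s$ we have $\xi(v)\ne0$, because $\ft v\ne0$. So the zeros lie away from $E$, and near them we may normalize $\xi(v)=1$. This identifies the zero locus with $\coprod_{\xi(a)=1}\cY_a$. The two localized top Chern classes on this locus agree. Indeed, the remaining equation $\xi(v-\ft v)=\xi(v)-\xi(v)^q=0$ cuts out the hypersurface $\xi(v)=1$ transversally.

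Pushing forward to $\widetilde S$ as before gives $q^{N-1}[c(Q_1)/(1-E)]_c$. For $c>0$ we have $p_*E^j=0$ when $0<j<c$, and $p_*E^c=(-1)^{c-1}[S_\xi]$. Thus
\begin{equation}\label{eq:euler2}
\sum_{\xi(a)=1}\langle\cY_a\rangle=q^{N-1}\big(c_c(Q_1)-(-1)^c[S_\xi]\big).
\end{equation}
This also holds for $c=0$, where $\widetilde S=S\smallsetminus S_\xi$.

Now sum \eqref{eq:euler2} over $\xi\ne0$. Each $a\neq0$ is counted $q^{m-1}$ times, so
\[
\sum_{a\ne0}\langle\cY_a\rangle=q^{N-m}\big((q^m-1)c_c(Q_1)-(-1)^c[\cZ^\flat]\big).
\]
Subtracting this from \eqref{eq:euler1} gives \eqref{eq:poisson}.
\end{proof}

\section{The functional equation for a simple reflection}

Fix a simple root $\alpha$. Let $P\supset B$ be the corresponding parabolic subgroup, with Levi subgroup $M\supset T$. Put $B_M=B\cap M$ and $A=M/M^{\rm der}$.

Since $G^{\rm der}$ is simply connected, there is a weight $\varpi$ with $\langle\varpi,\alpha^\vee\rangle=1$. The two-dimensional representation of $M$ with weights $\varpi$ and $\varpi-\alpha$ gives isomorphisms
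\[
M\cong\GL_2\times_{\Gm}A,\qquad T\cong\Gm\times A.
\]
The fiber product is taken with respect to $\det$ and the character $2\varpi-\alpha$ of $A$. A $P$-torsor thus has an associated rank two bundle $\cV$, and its reductions to $B$ are the line subbundles of $\cV$.

\subsection{The local operators}\label{ss:local}
In this subsection $\mu$ and $\lambda$ are single coweights. Put $l=\langle\varpi,\lambda\rangle$ and $l'=\langle\varpi,s_\alpha\lambda\rangle$. The coweights $\lambda$ and $s_\alpha\lambda$ have the same image $\kappa\in X_*(A)$. Abbreviate $Y^P=Y^P_\kappa(\mu)$.

A point of $Y^P$ determines a lattice $L\subset K((z))^2$ with determinant $z^{l+l'}O$. The subscheme $Y_\lambda(\mu)\subset Y^P$ is defined by the condition that $z^le_1$ is a primitive vector of $L$. The subscheme $Y_{s_\alpha\lambda}(\mu)$ is defined by the same condition on $z^{l'}e_1$.

Let $C$ be an irreducible component of $Y_\lambda(\mu)$. On a dense open subset $C^\circ\subset C$, the lattice $L$ has elementary divisors $(z^{l+a},z^{l-b})$, where
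\begin{equation}\label{eq:ab}
a,b\ge0,\qquad b-a=l-l'=\langle\alpha,\lambda\rangle .
\end{equation}
We call $a+b$ the \emph{width} of $C$.

Let $\fD$ be the variety of chains of lattices
\[
O^2=L_0\supset L_1\supset\dots\supset L_{a+b}
\]
with successive quotients of length one. It is smooth and projective of dimension $a+b$. The rule $L=z^{l-b}L_{a+b}$ defines an equivariant map $\fD\to\Gr_M$. This map is an isomorphism over the orbit of lattices with elementary divisors $(z^{l+a},z^{l-b})$. Let $\fD^\circ\subset\fD$ be the preimage of that orbit.

Define two locally closed, $L^+B_M$-stable subschemes of $\fD$:
\begin{align*}
R^\flat&=\{e_1\in L_a,\ \text{and $z^be_1$ is a primitive vector of $L_{a+b}$}\},\\
R^\sharp&=\{\text{$z^ae_1$ is a primitive vector of $L_{a+b}$}\}.
\end{align*}
They map to $\Gr_{B_M}$, and lie over the points $z^\lambda$ and $z^{s_\alpha\lambda}$ of $\Gr_T$ respectively.

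\begin{lemma}\label{l:R}
The scheme $R^\flat$ is smooth and irreducible of dimension $b$. The scheme $R^\sharp$ has dimension $a$, and is regularly embedded in $\fD$ with codimension $b$.
\end{lemma}

\begin{proof}
The condition $e_1\in L_a$ forces $L_j=\langle e_1,z^je_2\rangle$ for $j\le a$, and it implies $z^be_1\in L_{a+b}$. So $R^\flat$ is a non-empty open subset of the tower of $\PP^1$-bundles formed by the last $b$ steps.

The vector $z^ae_1$ always lies in $L_a$. Hence $R^\sharp$ is open in the zero locus of a section of the rank $b$ bundle $L_a/L_{a+b}$. It remains to compute its dimension.

Let $n_j$ be the least integer with $z^{n_j}e_1\in L_j$. Given $L_j$, one choice of $L_{j+1}$ has $n_{j+1}=n_j$. The other choices form an affine line and have $n_{j+1}=n_j+1$. On $R^\sharp$ we have $n_0=0$ and $n_{a+b}=a$. So $R^\sharp$ is a finite union of pieces of dimension $a$.
\end{proof}

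Let $Z\subset Y^P\times_{\Gr_M}\fD$ be the reduced closure of $L^+P\cdot C^\circ$. It is integral, stable under $L^+P$, and proper over $Y^P$. For $?\in\{\flat,\sharp\}$, apply the Gysin map of $R^?\hookrightarrow\fD$ to $[Z]$. Then push forward along the proper maps
\[
R^\flat\times_\fD Z\to Y_\lambda(\mu),\qquad R^\sharp\times_\fD Z\to Y_{s_\alpha\lambda}(\mu).
\]
Call the resulting classes $v^\flat(C)$ and $v^\sharp(C)$.

\begin{lemma}\label{l:basis}
We have $v^\flat(C)\in V(\mu)_\lambda$ and $v^\sharp(C)\in V(\mu)_{s_\alpha\lambda}$. As $C$ varies, the classes $v^\flat(C)$ form a basis of $V(\mu)_\lambda$.
\end{lemma}

\begin{proof}
The group $L^+P$ acts transitively on $\fD^\circ$. One of its stabilizers is the preimage of $L^+M\cap z^\eta L^+Mz^{-\eta}$, for a coweight $\eta$, and is smooth and connected. Hence $Z|_{\fD^\circ}\to\fD^\circ$ is flat with geometrically integral fibers.

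The restriction of $Z$ over $R^\flat\cap\fD^\circ$ is therefore an integral subscheme of $Y_\lambda(\mu)$. It contains $C^\circ$, because $L_a=O^2\cap z^{-b}L_{a+b}$ on $\fD^\circ$. Since $C$ is an irreducible component, this subscheme is dense in $C$.

It follows that $\dim Z=\dim C+a$. So $v^\flat(C)$ has dimension $\langle\rho,\mu+\lambda\rangle$, and by \eqref{eq:ab} the class $v^\sharp(C)$ has dimension $\langle\rho,\mu+s_\alpha\lambda\rangle$. It also follows that $v^\flat(C)-[C]$ is a combination of components of smaller width. This triangularity proves the last assertion.
\end{proof}

\begin{defn}
Define $S_\alpha\colon V(\mu)_\lambda\to V(\mu)_{s_\alpha\lambda}$ by
\[
S_\alpha\,v^\flat(C)=(-1)^a\,v^\sharp(C).
\]
For several legs, $S_\alpha\colon V_\lambda\to V_{s_\alpha\lambda}$ is the tensor product of these maps.
\end{defn}

\begin{remark}
Suppose that $\mu$ is minuscule. Then $Y^P$ is a single $P$-orbit in a flag variety, and $\fD$ is a point or $\PP^1$. The map $S_\alpha$ sends the Schubert cell of weight $\lambda$ to the cell of weight $s_\alpha\lambda$. A minus sign appears exactly when $\langle\alpha,\lambda\rangle=-1$.
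\end{remark}

\subsection{The global relation}
We return to $r$ legs. Let $\cT\in\fT^\lambda$. Write $\cL=\cT_\varpi$, and let $\cA$ be the $A$-shtuka induced by $\cT$. Then $\cT'=s_\alpha*\cT$ also induces $\cA$, and
\[
\cL':=\cT'_\varpi=\cA_{2\varpi-\alpha}\otimes\cL^{-1}\otimes\omega^{-1}.
\]

Choose a component $C_i$ of $Y_{\lambda_i}(\mu_i)$ for each $i$. Applying \S\ref{ss:local} at each leg gives integers $a_i,b_i$ and bounds $\fD$, $R^\flat$, $R^\sharp$ and $Z$. Put $v^?=\bigotimes_iv^?(C_i)$. Since $\sum\lambda_i=0$, equation \eqref{eq:ab} gives
\[
c:=\sum a_i=\sum b_i,\qquad S_\alpha v^\flat=(-1)^cv^\sharp .
\]

Consider the correspondence
\[
\Sht_M^\fD(\cA)\xleftarrow{\ \pi\ }\Sht_P^Z(\cA)\xrightarrow{\ f\ }\Sht .
\]
The stack on the left is smooth of pure dimension $2c$, by Lemma \ref{l:model}. The map $f$ is proper, by Proposition \ref{p:finite}. Choose a quasi-compact open substack $S\subset\Sht_M^\fD(\cA)$ containing $\pi(f^{-1}U)$.

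Since $S$ is smooth, its Chow classes can be intersected with cycles on any stack over it \cite[\S8.1]{Ful}, \cite{Vis}. We obtain a linear map
\[
\Phi\colon\Ch^c(S)\to\Ch_d(U),\qquad\Phi(\gamma)=f_*\big(\pi^*\gamma\cap[f^{-1}U]\big).
\]

\begin{lemma}\label{l:transport}
The map $\Phi$ sends the class of $\Sht_{B_M}^{R^\flat}(\cT)$ to $h(\cT,v^\flat)$, and the class of $\Sht_{B_M}^{R^\sharp}(\cT')$ to $h(\cT',v^\sharp)$. The same holds after twisting $\cT$ or $\cT'$ by an element of $\alpha^\vee(\Pic X)$.
\end{lemma}

\begin{proof}
The cases are identical, so we write $R=R^\flat$. We suppress the restrictions to $S$ and $U$.

The map $j\colon\fL^R_{B_M}\to\fL^\fD_M$ is a regular embedding followed by a smooth map, by Lemma \ref{l:R}. The finite map $i\colon\Sht^R_{B_M}(\cT)\to S$ factors as
\[
\Sht^R_{B_M}(\cT)\xrightarrow{\ \iota\ }S\times_{\fL_M^\fD}\fL_{B_M}^R\longrightarrow S .
\]
The source and target of $\iota$ are smooth over $\fL_{B_M}^R$, by Lemma \ref{l:model}(1). Hence $\iota$ is a local complete intersection morphism, and after any base change its Gysin map takes flat pullbacks from $\fL_{B_M}^R$ to flat pullbacks \cite[Propositions 6.5, 6.6]{Ful}. Moreover $i^!=\iota^!j^!$. The class to be computed is the pushforward to $\Sht$ of $i^![\Sht_P^Z(\cA)]$.

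By Lemma \ref{l:model}(2), the class $[\Sht_P^Z(\cA)]$ is the pullback of $[\fL_P^Z]$ along two smooth maps,
\[
\Sht_P^Z(\cA)\longrightarrow S\times_{\fL_M^\fD}\fL_P^Z\longrightarrow\fL_P^Z .
\]
Gysin maps commute with flat pullback. Therefore $i^![\Sht_P^Z(\cA)]$ is the flat pullback of $j^![\fL_P^Z]$ along
\[
\Sht_B^{R\times_\fD Z}(\cT)\longrightarrow\fL_B^{R\times_\fD Z}=\fL_{B_M}^R\times_{\fL_M^\fD}\fL_P^Z .
\]

The class $j^![\fL_P^Z]$ is the equivariant version of the Gysin class used to define $v^\flat$. Its proper pushforward to $\prod[L^nB\backslash Y_{\lambda_i}(\mu_i)]$ is top-dimensional, so it is determined by the underlying non-equivariant cycle, which is $v^\flat$. Since proper pushforward commutes with flat pullback, we obtain $h(\cT,v^\flat)$.

A twist by $\alpha^\vee(\Pic X)$ changes neither $\lambda$ nor $\cA$. This gives the last assertion.
\end{proof}

For a function $F$ of the same kind as $\Eis$, define
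\[
(\sigma_\alpha F)(\cT)=F(s_\alpha*\cT)\circ S_\alpha .
\]
Then $\sigma_\alpha\circ[t]=[s_\alpha t]\circ\sigma_\alpha$ for all $t\in\Lambda$.

\begin{prop}\label{p:rank one}
The function $\delta_\alpha\zeta_\alpha\Eis$ is fixed by $\sigma_\alpha$.
\end{prop}

\begin{proof}
Keep the notation above. Let $\cV$ be the universal rank two shtuka over $S$, and put $\cF=\cV\otimes\cL^{-1}$. At $x_i$, trivialize $\ft\cV$ and $\ft\cL$. Then $\ft\cF$ is the lattice $L_0$, and $\cF$ is the lattice $z^{-b_i}L_{a_i+b_i}$. Both contain $L_{a_i}$, with colengths $a_i$ and $b_i$ respectively.

The lattices $L_{a_i}$ thus define a diagram $\cF\hookleftarrow\cF^\flat\hookrightarrow\ft\cF$ as in \S\ref{s:poisson}. Since $\det\cV=\cA_{2\varpi-\alpha}$, its Serre dual has
\[
\cE=\cV\otimes\cL'^{-1},\qquad
\chi(\cE)=-\chi(\cF)=\langle\alpha,\deg\cT\rangle+2g-2=\langle\alpha,e(\cT)\rangle .
\]

A nowhere vanishing Frobenius-invariant section of $\cF$ is a reduction of the $M$-shtuka to $B_M$, with an identification of the induced $T$-shtuka with $\cT$. It lies in $\cF^\flat$ exactly when the positions lie in $R^\flat$. In the same way, such a section of $\cE$ is a reduction inducing $\cT'$, and its positions lie in $R^\sharp$. So \eqref{eq:sat} gives the following decompositions over $S$:
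\[
\cZ^\flat=\coprod_{D\ge0}\Sht_{B_M}^{R^\flat}\big(\cT\otimes\alpha^\vee(\cO(D))\big),\qquad
\cZ^\sharp=\coprod_{D\ge0}\Sht_{B_M}^{R^\sharp}\big(\cT'\otimes\alpha^\vee(\cO(D))\big).
\]
By Lemmas \ref{l:model} and \ref{l:R}, the first stack is smooth of pure dimension $c$, and the second has dimension at most $c$. Hence Proposition \ref{p:poisson} applies.

Apply $\Phi$ to \eqref{eq:poisson}, and multiply by
\[
(-1)^cq^{\langle\rho,e(\cT')\rangle}=(-1)^cq^{\langle\rho,e(\cT)\rangle-\chi(\cE)} .
\]
Lemma \ref{l:transport} and the definition \eqref{eq:Eis} then give
\begin{equation}\label{eq:polar}
\big(\zeta_\alpha\Eis-\sigma_\alpha\zeta_\alpha\Eis\big)(\cT)(v^\flat)
=(-1)^c\Big(q^{\langle\rho,s_\alpha e(\cT)\rangle}\Phi(c_c(Q_0))-q^{\langle\rho,e(\cT)\rangle}\Phi(c_c(Q_1))\Big).
\end{equation}

Twisting $\cT$ by $\alpha^\vee(\mathcal N)$ does not change $S$ or $\Phi$. It does not change the isomorphism classes of $Q_0$ and $Q_1$ either, since $\mathcal N$ is trivial near the legs. So $y_\alpha$ multiplies the two terms on the right of \eqref{eq:polar} by $q^{-1}$ and $q$ respectively, and $\delta_\alpha$ kills both.

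The vectors $v^\flat$ span $V_\lambda$ by Lemma \ref{l:basis}, and $\delta_\alpha$ commutes with $\sigma_\alpha$. This proves the proposition.
\end{proof}

\part{The continuation}

\section{Proof of the main theorem}

\subsection{Functions supported in a cone}
Let $\fF$ be the space of functions that assign to each $\cT\in\fT^\lambda$ an element of $\Hom(V_\lambda,\Ch_d(U))$. Let $\fF^-\subset\fF$ consist of the functions on whose support $\langle\nu,e(\cT)\rangle$ is bounded above for every $\nu\in\Xi$. Let $\fF_c\subset\fF^-$ consist of the finitely supported functions. It is a free module over $\CC[\Lambda]$. By Proposition \ref{p:finite}(2), we have $\Eis\in\fF^-$.

Let $\beta$ be a positive root. A formal sum of operators $[\beta^\vee(\mathcal M)]$, with $\deg\mathcal M$ bounded below, acts on $\fF^-$. Put $b_\beta=2-y_\beta-y_\beta^{-1}$, and also $b_{-\beta}=b_\beta$. We have
\[
b_\beta=-y_\beta^{-1}(1-y_\beta)^2,\qquad
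\delta_\beta=-y_\beta^{-1}(1-qy_\beta)(1-q^{-1}y_\beta).
\]
The lowest terms of $b_\beta$, $\delta_\beta$ and $\zeta_\beta$ are units. So these operators are invertible on $\fF^-$.

\begin{lemma}\label{l:poly}
The operator $f_\beta:=b_\beta\delta_\beta\zeta_\beta$ lies in $\CC[\Lambda]$.
\end{lemma}

\begin{proof}
If $\deg\mathcal M>2g-2$, Riemann--Roch shows that the coefficient of $[\beta^\vee(\mathcal M)]$ in $\zeta_\beta$ is
\[
\frac{q^{1-g}-q^{-\deg\mathcal M}}{q-1}.
\]
Hence $(1-y_\beta)(1-q^{-1}y_\beta)\zeta_\beta$ has only finitely many terms.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Put $b=\prod_{\beta>0}b_\beta$ and
\[
F=b\cdot\Eis^*=\Big(\prod_{\beta>0}f_\beta\Big)\Eis\in\fF^- .
\]
For a simple root $\alpha$ we have $F=b_\alpha F_\alpha$, where
\[
F_\alpha=\Big(\prod_{\beta>0,\ \beta\ne\alpha}f_\beta\Big)\,\delta_\alpha\zeta_\alpha\Eis .
\]
The product in parentheses lies in $\CC[\Lambda]$, by Lemma \ref{l:poly}. It is fixed by $s_\alpha$, which permutes the positive roots other than $\alpha$. Proposition \ref{p:rank one} therefore gives
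\begin{equation}\label{eq:sym}
\sigma_\alpha F_\alpha=F_\alpha,\qquad\sigma_\alpha F=F .
\end{equation}

\emph{The function $F$ has finite support.} By \eqref{eq:sym}, the set
\[
\Sigma=\{e(\cT):F(\cT)\ne0\}\subset X_*(T)
\]
is stable under every simple reflection, and hence under the Weyl group. Every dominant weight is bounded above on $\Sigma$. Therefore every weight is bounded above on $\Sigma$, and $\Sigma$ is finite. Only finitely many $\lambda$ have $V_\lambda\ne0$, and $\Pic^0(X)$ is finite. Thus $F\in\fF_c$.

\emph{The function $F$ is divisible by $b$ in $\fF_c$.} Let $\alpha$ be simple. Since $F_\alpha$ lies in $\fF^-$ and is fixed by $\sigma_\alpha$, it has finite support on each orbit of $y_\alpha$. On an orbit where $b_\alpha F_\alpha=F$ vanishes, $F_\alpha$ must therefore vanish too. Hence $F_\alpha\in\fF_c$, and $F\in b_\alpha\fF_c$.

If $F\in b_\beta\fF_c$, then $F=\sigma_\alpha F\in b_{s_\alpha\beta}\fF_c$. Every root is conjugate to a simple root, so $F\in b_\beta\fF_c$ for all $\beta$. The ring $\CC[\Lambda]$ is a finite product of Laurent polynomial rings. In each factor the elements $b_\beta$, for $\beta>0$, are non-zero and pairwise coprime, because distinct positive coroots are not proportional. As $\fF_c$ is free, we conclude that $F=bF_0$ with $F_0\in\fF_c$.

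The operator $b$ is injective on $\fF^-$, so $\Eis^*=F_0$. This proves (1).

Finally, $b$ is invariant under the Weyl group. Thus \eqref{eq:sym} gives $b\,(\sigma_\alpha F_0-F_0)=0$ in $\fF_c$, and so $\sigma_\alpha F_0=F_0$. This proves (2). \qed

\subsection{Proof of Corollary \ref{c:main}}
In $\fF^-$ we have
\begin{equation}\label{eq:invert}
\Eis=\Big(\prod_{\beta>0}\delta_\beta^{-1}\zeta_\beta^{-1}\Big)\Eis^* .
\end{equation}
So each value of $\Eis$ is a finite linear combination of values of $\Eis^*$. By Theorem \ref{th:main}(1), only finitely many of these are non-zero. Each is a linear map from a finite-dimensional space $V_\lambda$. This proves (1).

Under the transform $F\mapsto\sum_tF(\cT\otimes t)(v)\,\chi(t)^{-1}$, the operator $[t]$ becomes multiplication by $\chi(t)$. In particular $\zeta_\beta$ becomes multiplication by $L(1,\chi\circ\beta^\vee)$. The series for $\delta_\beta^{-1}$ converges absolutely when $|\chi(y_\beta)|<q^{-1}$. By the Euler product, the series for $\zeta_\beta^{-1}$ converges absolutely when $|\chi(y_\beta)|<1$. The transform of $\Eis^*$ is a Laurent polynomial, so (2) follows from \eqref{eq:invert}. \qed

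\end{document}
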